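\documentclass[a4paper,12pt,reqno]{revtex4}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\newcommand{\caG}{\mathcal G}
\newcommand{\caL}{\mathcal L}
\newcommand{\caM}{\mathcal M}
\newcommand{\caR}{\mathcal R}
\newcommand{\caT}{\mathcal T}
\newcommand{\sfw}{\mathsf w}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfm}{\mathsf m}
\newcommand{\id}{\mathrm d}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
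\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}

\begin{document}

\title{McLennan ensembles for infinite systems, near and far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary laws of finite-range, non-conservative jump
processes on $\Z^d$, in any dimension and without assuming detailed
balance, monotonicity or weak coupling. We prove that the dynamics whose
stationary law is a strongly mixing Gibbs measure, for an exponentially
decaying potential, form an open set. On that set the potential is
analytic in the rates, and its variation is given by an exact formula in
terms of entropy flux and dynamical activity. At an equilibrium point the
first order is McLennan's correction. His expansion therefore converges,
uniformly in volume and time, throughout the strong mixing regime. The
resulting ensemble can be continued away from equilibrium until its
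potential ceases to be short-ranged or strong mixing is lost.
\end{abstract}

\maketitle

\section{Introduction}

McLennan \cite{mac} proposed to describe a driven steady state by an
ensemble
\begin{equation}\label{mac}
 \rho(\si)\propto e^{-\beta U(\si)+W(\si)}
\end{equation}
in which the correction $W$ is read off from the dissipation. Maes and
Neto\v{c}n\'y \cite{MN} made this a theorem for finite Markov systems: to
first order in the driving, $-W(\si)$ is the transient part of the
entropy flux released from $\si$. They also wrote an exact finite-time
formula, involving the dynamical activity, from which a cumulant
expansion might start, and they asked for an interpretation of the higher
orders. Expansions of this kind appear in \cite{KN,CMW}.

On a finite state space, however, every positive law has the form
\eqref{mac}. To have an ensemble in the sense of statistical mechanics
one needs $W$ to be a sum of local terms, at a driving strength that does
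not shrink with the volume. This raises three questions.

(1) Is $W$ a potential?---Whether irreversible lattice dynamics have
Gibbsian stationary laws is an old problem \cite{Lig,LMS,EFS}. To our
knowledge, the positive answers concern small perturbations of
independent spins \cite{LMS,MV,MN02} and models built to preserve a given
Gibbs measure \cite{Kun,GB}. Less is known near an interacting
equilibrium. Local averages are stable under rapid mixing \cite{CLMP}.
Persistence of uniqueness was conjectured in \cite{CDS} and proved for
ferromagnetic Glauber dynamics, using monotonicity, in \cite{CD}. Locality
of the correction has been argued at leading order in \cite{CG}. Examples
for quantum Markov dynamics show that rapid mixing itself can be unstable
\cite{MRS}. We prove that $W$ is an exponentially decaying potential near
every strongly mixing equilibrium, for every finite-range
non-conservative dynamics.

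(2) Does the expansion converge?---It does, in a complex neighborhood of
zero driving that is independent of volume and time. The thermodynamic
limit, the stationary limit and the expansion can be taken in any order.

(3) Must the reference be an equilibrium?---No, and this is our main
result. Any dynamics with a strongly mixing, short-range Gibbsian
stationary law can serve as reference, however large its entropy
production. The nearby dynamics are again of that type. McLennan's
formula thereby becomes an exact differential equation for the potential,
valid on an open set of rates.

Section \ref{set} states the results and gives examples. The proof has
three parts. In Section \ref{trial} we replace the reference potential by
a finite-range trial potential, which is almost stationary. In Section
\ref{forget} we show that the dynamics forgets a local change of its
initial state, even to an observer who sees the whole final configuration
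and all the distant noise. That estimate, obtained from a balance of
conditional entropies, takes the place of monotonicity or weak coupling.
In Section \ref{expand} it makes a cluster expansion contract. Section
\ref{proof} puts the parts together.

\section{Lattice jump processes}\label{set}

\subsection{Set-up and assumptions}

Let $\Sigma$ be a finite set and $\Omega=\Sigma^{\Z^d}$. Distances are in
the sup-norm, $B_r=\{x:|x|\le r\}$, and a set is connected if it is
connected by steps of length one. We write $\si^{y,s}$ for $\si$ with the
spin at $y$ set to $s$, and $\osc_yF$ for the largest change of $F$ when
only that spin changes.

Fix $r_0\ge1$ and a finite set $\caM$ of involutions of
$\Sigma^{B_{r_0}}$, the \emph{moves}. Flips and exchanges are the usual
examples. A move is \emph{on-site} if it is a permutation of the value of
the spin at the origin. We assume that the on-site moves generate a
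transitive group on $\Sigma$, which excludes conservation laws. The jump
$j=(x,g)$ applies $g\in\caM$ to the spins in $x+B_{r_0}$. Its result is
$\si^j$, and $F^j(\si)=F(\si^j)$. The rates are strictly positive
functions $c_g$ on $\Sigma^{B_{r_0}}$, with translates $c_j$, and the
generator is
\[
 \caL F=\sum_jc_j\,(F^j-F).
\]
The rates form an open cone $\caC$ in a finite-dimensional space.

A \emph{short-range potential} is a translation-invariant family
$\Phi=(\Phi_X)$, indexed by finite connected sets, with $\Phi_X$ depending
on the spins in $X$ and
\[
 \|\Phi\|_m=\sum_{X\ni0}e^{m|X|}\,\|\Phi_X\|_\infty<\infty
 \quad\text{for some }m>0 .
\]
The cost of a jump is $\Delta_j\Phi=\sum_X(\Phi_X^j-\Phi_X)$. Let
$\gamma_V^\tau$ be the Gibbs law in a finite set $V$, with weight
$\exp(-\sum_X\Phi_X)$ and boundary condition $\tau$. We call $\Phi$
\emph{strongly mixing} if there are $C,\theta>0$ such that
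\begin{equation}\label{SM}
 \bigl\|\gamma_V^\tau|_{V'}-\gamma_V^{\tau'}|_{V'}\bigr\|_{\rm TV}
 \le C|V'|\,e^{-\theta\dist(y,V')}
\end{equation}
whenever $V'\subset V$ and $\tau,\tau'$ differ only at a site
$y\notin V$. This is the complete analyticity condition of Dobrushin and
Shlosman \cite{DS}. Our object is the set
\[
 \caG=\Bigl\{c\in\caC:\
 \begin{array}{l}\text{some stationary law of $c$ is Gibbs for a}\\
 \text{strongly mixing short-range potential}\end{array}\Bigr\}.
\]

Rates near $c$ are written $c_je^{a_j}$, where $a=(a_g)$ is a family of
functions on $\Sigma^{B_{r_0}}$ with sup-norm $\|a\|$. In the language of
local detailed balance, the added work in the jump $j$ is given by
$\beta F_j=a_j-a_j^j$. Consider the process on the torus of side $N$
during $[0,t]$. The added entropy flux and the added traffic are
\begin{align*}
 S&=\beta\sum_{\text{jumps}}F_j(\si_{s-}),\\
 \caT&=2\int_0^t\sum_jc_j(e^{a_j}-1)(\si_s)\,\id s
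 -\sum_{\text{jumps}}\bigl[a_j(\si_{s-})+a_j(\si_s)\bigr].
\end{align*}
Under time reversal $S$ is odd and $\caT$ is even, and the Girsanov
density of the perturbed process is $e^{(S-\caT)/2}$.

Let $\rho_N$ be the stationary law of $c$ on the torus, and let
$\langle\cdot\rangle_N$ refer to that stationary process. If we start
from $\rho_N$ and switch on $a$, the law at time $t$ is
$\rho_NZ^a_{N,t}$, where
\begin{equation}\label{Z}
 Z^a_{N,t}(\si)=\bigl\langle e^{(S-\caT)/2}\,\big|\,\si_t=\si\bigr\rangle_N .
\end{equation}
This expression makes sense for complex $a$. When $c$ satisfies detailed
balance, time reversal turns it into
$\langle e^{-(S+\caT)/2}\rangle_\si$, the formula in Section IV of
\cite{MN}. A configuration in $\Omega$ is put on the torus by restricting
it to a box centered at the origin.

\subsection{McLennan formula}

\begin{theorem}\label{main}
The set $\caG$ is open. More precisely, for each $c\in\caG$ there are
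$a_0,m_0>0$ and an integer $L$ with the following properties.

{\rm(i)} For real $a$ with $\|a\|<a_0$, the rates $ce^a$ have a unique
stationary law $\mu_a$, which is approached exponentially fast from every
initial configuration. It is Gibbs for a strongly mixing short-range
potential $\Phi_a$.

{\rm(ii)} The map $a\mapsto\Phi_a$ extends to a bounded holomorphic map
from the complex ball $\|a\|<a_0$ to the potentials with norm
$\|\cdot\|_{m_0}$. For every local $f$, the average $\mu_a(f)$ extends
holomorphically to the same ball.

{\rm(iii)} Let $N\ge20L$ run through multiples of $L$. On that ball
$Z^a_{N,t}$ has no zeros, for any $N$ and $t$, and for every jump $j$,
\begin{equation}\label{exact}
 \Delta_j\Phi_a(\si)=\Delta_j\Phi_0(\si)-
 \lim_{N,t\to\infty}\log\frac{Z^a_{N,t}(\si^j)}{Z^a_{N,t}(\si)} .
\end{equation}
Here $N$ and $t$ tend to infinity in any manner, and the logarithm is the
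branch that vanishes at $a=0$. The convergence is uniform in $\si$ and
locally uniform in $a$.
\end{theorem}

\begin{remark}
By Cauchy's formula, \eqref{exact} can be differentiated in $a$ any
number of times under the limit. Each order of the potential is thus a
difference of joint cumulants of entropy flux and traffic, taken over the
past of the reference process given its present state. The terms that
grow with time or volume cancel in the difference, and the series
converges. In particular, along a smooth curve $c_\ve$ in $\caG$,
\begin{equation}\label{flow}
 \frac{\id}{\id\ve}\Delta_j\Phi(\si)=-\frac12\lim_{N,t\to\infty}
 \Bigl[\langle\dot S-\dot\caT\,|\,\si_t=\si^j\rangle_N
 -\langle\dot S-\dot\caT\,|\,\si_t=\si\rangle_N\Bigr].
\end{equation}
The averages are in the steady process with rates $c_\ve$, and
$\dot S,\dot\caT$ are the parts linear in $a=\partial_\ve\log c_\ve$.
Equation \eqref{flow} is the form that McLennan's formula takes at a
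finite distance from equilibrium.
\end{remark}

The theorem is proved in Sections \ref{trial}--\ref{proof}. We first draw
two consequences. At equilibrium the traffic can be eliminated from the
first order.

\begin{corollary}
Suppose that $c$ satisfies detailed balance for a finite-range, strongly
mixing potential $\beta U$. Perturb it by $\ve a$, with $a$ real and
fixed, and put $w_x=\sum_gc_{x,g}F_{x,g}$, where $\beta F_j=a_j-a_j^j$.
For small $\ve$ the stationary law on $\Z^d$ is Gibbs. Its potential is a
convergent power series in $\ve$, which begins as
\[
 \Delta_j\Phi_{\ve a}(\si)=\beta\Delta_jU(\si)+\ve\beta\sum_x\int_0^\infty
 \bigl[\langle w_x(\si_s)\rangle_{\si^j}-\langle w_x(\si_s)\rangle_\si\bigr]\id s
 +O(\ve^2).
\]
The averages are in the infinite equilibrium process started from the
indicated state.
\end{corollary}

\begin{proof}
Clearly $c\in\caG$. By reversibility,
$\langle\dot S-\dot\caT\,|\,\si_t=\si\rangle_N
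=-\langle\dot S+\dot\caT\rangle_\si$. The Girsanov density has mean one,
so $\langle\dot\caT\rangle_\si=\langle\dot S\rangle_\si
=\beta\sum_x\int_0^t\langle w_x(\si_s)\rangle_\si\,\id s$. Insert this in
\eqref{flow}, and let first $N$ and then $t$ tend to infinity. The sum
and the integral converge absolutely, by Theorem \ref{main}(i) and finite
speed of propagation.
\end{proof}

\begin{corollary}\label{cont}
Let $c_\ve$, $0\le\ve<\ve_1$, be a real-analytic curve in $\caC$ with
$c_0\in\caG$. There is $\ve_*\in(0,\ve_1]$ such that, on $[0,\ve_*)$, the
rates lie in $\caG$ and the costs $\Delta_j\Phi$ are analytic in $\ve$ and
solve \eqref{flow}. If $\ve_*<\ve_1$, then there is no sequence
$\ve_n\uparrow\ve_*$ along which the potentials are bounded in one norm
$\|\cdot\|_m$ and satisfy \eqref{SM} with common constants.
\end{corollary}

\begin{proof}
Let $\ve_*$ be the first exit time from the open set $\caG$. Along a
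sequence as described, a subsequence of the potentials converges in
$\|\cdot\|_{m/2}$, and the limit satisfies \eqref{SM}. A weak limit of the
stationary laws is Gibbs for it and is stationary for $c_{\ve_*}$. Then
$c_{\ve_*}\in\caG$, a contradiction.
\end{proof}

\subsection{Examples}

It is enough to have \eqref{SM} for sets that are unions of cubes of some
fixed tiling. One then regards each cube as a single spin and applies the
theorem on the lattice of cubes. In two dimensions this form of
\eqref{SM} follows from weak mixing \cite{MOS}. It therefore holds for the
planar Ising and Potts ferromagnets at every temperature above the
transition \cite{MOS,Ale,BDC}. Any weak finite-range driving of any
reversible dynamics in our class for these models, monotone or not, has a
Gibbsian steady state.

Two further examples are far from equilibrium. The first is the directed
Ising model on $\Z^2$, with flip rates
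$\exp[-2\beta\si_x(\si_{x+e_1}+\si_{x+e_2})]$. It preserves the Ising
measure \cite{Kun,GB}. For every $\beta<\beta_c$, all nearby dynamics have
Gibbsian steady states, although in general none of them is explicit.

The second is the driven lattice gas with adsorption and evaporation.
Particles hop under exclusion in a constant field, and they are created
and removed at positive rates. Without interaction a Bernoulli measure is
stationary for every field. Hence, for any field and however slow the
creation and removal, the steady state of the gas with a sufficiently
weak interaction is Gibbs, with a potential analytic in that interaction.

\section{Trial ensembles}\label{trial}

Below, $C$ denotes constants that may depend on the reference dynamics
and its potential, but not on the scales $r,R,L,T,N$ introduced later.
Changing one spin multiplies a Gibbs weight by a factor that is bounded
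in terms of $\|\Phi\|_m$; we call this \emph{finite energy}.

\subsection{Stability of strong mixing}

For a finite-volume Gibbs law $q$ and a density $f$, put
\[
 \caD_y(f)=\sum_{s\in\Sigma}
 q\Bigl[\bigl(\sqrt{f(\si^{y,s})}-\sqrt{f(\si)}\bigr)^2\Bigr],
\]
and let $H(\cdot|\cdot)$ be relative entropy. The next lemma is classical
for finite range \cite{DS,SZ}. We need it for infinite range. Its proof
combines the comparison method of Dobrushin and Shlosman with an
induction of Marton \cite{Mar}.

\begin{lemma}\label{static}
Let $\Phi$ be strongly mixing with $\|\Phi\|_m<\infty$. Then all $\Psi$ in
some $\|\cdot\|_m$-neighborhood of $\Phi$ are strongly mixing. Moreover,
there are constants $\alpha,C$ such that all their Gibbs laws
$q=\gamma_V^\tau$ satisfy
\begin{equation}\label{LS}
 H(fq|q)\le\alpha\sum_{y\in V}\caD_y(f),\qquad
 \log q\bigl[e^{F-q[F]}\bigr]\le C\sum_{y\in V}(\osc_yF)^2 .
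\end{equation}
\end{lemma}

\begin{proof}
Take a cube $B=B_n$ and put $s=n^{1/(d+2)}$. Let $V'\subset B$, and let two
boundary conditions differ at one site $y\notin B$. The two Gibbs laws of
$\Psi$ in $V'$ can be coupled so that they differ at $x$ with probability
at most
\[
 k(x,y)=\begin{cases}
 Ce^{-m\dist(y,B)}&\text{if }\dist(y,B)>s,\\
 \mathbf 1\{|x-y|\le s\}+Cn^d\bigl(e^{-\theta s}+\|\Psi-\Phi\|_m\bigr)
 &\text{otherwise.}\end{cases}
\]
The first line follows from the decay of the potential. For the second,
couple optimally on $V'\setminus(y+B_s)$, use \eqref{SM} for $\Phi$, and
note that the laws for $\Psi$ and $\Phi$ differ by at most
$Cn^d\|\Psi-\Phi\|_m$.

Put $\theta'=\min(m/2,1/n)$. Since $n^{d-1}s^{d+1}=o(n^d)$, we can fix $n$
large, and then the neighborhood small, so that
\begin{equation}\label{fs}
 \sum_{x\in B,\,y\notin B}k(x,y)\,e^{\theta'|x-y|}\le|B|/2 .
\end{equation}
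Constants may now depend on $n$.

Let $q=\gamma_V^\tau$ and $\nu=fq$. Define a Markov chain on pairs
$(\si,\si')$ as follows. Choose $z$ uniformly among the sites for which
$V_z=V\cap(z+B)$ is nonempty. Resample $\si$ in $V_z$ from $\nu$, and
$\si'$ in $V_z$ from $q$, each given its remaining spins. To couple the
two updates, first couple $\nu(\cdot|\si)$ and $q(\cdot|\si)$ optimally.
Then pass from the condition $\si$ to $\si'$ one site at a time, gluing
the couplings above.

A Ces\`aro limit started from $\nu\otimes q$ is a stationary coupling of
$\nu$ and $q$. Let $\chi_x$ be its probability of disagreement at $x$,
with $\chi=0$ outside $V$. Let $\iota_z$ be the $\nu$-average of the total
variation distance between $\nu(\cdot|\si)$ and $q(\cdot|\si)$ in $V_z$.
Stationarity gives
\begin{equation}\label{comp}
 \chi_x\le\frac1{|B|}\sum_{z\in x-B}\Bigl[\iota_z+
 \sum_{y\notin z+B}k(x-z,y-z)\,\chi_y\Bigr].
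\end{equation}
The last term is a convolution. By \eqref{fs} its kernel has mass at most
$1/2$, even with the weight $e^{\theta'|\cdot|}$.

First take $\nu=\gamma_V^{\tau'}$, where $\tau'$ differs from $\tau$ at
$y$. Then $\iota_z\le Ce^{-m|z-y|}$, so \eqref{comp} yields
$\chi_x\le Ce^{-\theta'|x-y|}$. This proves \eqref{SM} for $\Psi$.

For general $\nu$, \eqref{comp} yields $\sum\chi_x^2\le4\sum\iota_z^2$.
Bound total variation by Hellinger distance, and use the Poincar\'e
inequality in $V_z$, whose constant is bounded by finite energy. This
gives $\iota_z^2\le C\sum_{y\in V_z}\caD_y(f)$. Finite energy also gives
$H(\nu_x|q_x)\le C\chi_x^2$ for the one-site marginals. Hence, for some
$\alpha$ and all $V,\tau,\nu$,
\[
 \sum_{x\in V}H(\nu_x|q_x)\le\alpha\sum_{y\in V}\caD_y(f).
\]
We now use induction on $|V|$. Conditioning on the spin at $x$ gives
$H(\nu|q)\le H(\nu_x|q_x)+\alpha\sum_{y\ne x}\caD_y(f)$. Averaging over
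$x\in V$ proves the first inequality in \eqref{LS}, with the same
$\alpha$. The second follows by Herbst's argument, because finite energy
gives $\caD_y(e^{tF})\le Ct^2(\osc_yF)^2q[e^{tF}]$.
\end{proof}

\subsection{Truncation}

From now on we fix $c\in\caG$, its stationary Gibbs law $\mu$, and a
strongly mixing potential $\Phi$ for $\mu$ with $\|\Phi\|_m<\infty$. Let
$\Phi^r$ consist of the terms with $|X|\le r$. Since $\Phi^r\to\Phi$ in
$\|\cdot\|_{m/2}$, the inequalities \eqref{LS} hold for $\Phi^r$, uniformly
in large $r$. Put
\[
 R=r+r_0,\qquad c_j^r=c_j^j\,e^{-\Delta_j\Phi^r},
\]
where $c_j^j(\si)=c_j(\si^j)$. The rates $c_j$ and $c^r_j$ depend only on
the spins in $x+B_R$. They lie in $[1/K,K]$, with $K$ independent of $r$.

We let $\lambda$ denote either $c$ or $c^r$, and $\lambda^\dagger$ the
other one. If $\pi$ is a Gibbs law of $\Phi^r$ on a torus, or on a finite
set containing $x+B_R$, then
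\begin{equation}\label{dual}
 \pi[\lambda_jF^j]=\pi[\lambda_j^\dagger F].
\end{equation}

\begin{lemma}\label{resid}
The formal sum $V=\sum_j(c_j^r-c_j)$ changes by at most
$\eta=Cr^de^{-mr}$ when one spin is changed.
\end{lemma}

\begin{proof}
Let $c_j^*=c_j^je^{-\Delta_j\Phi}$ be the time-reversed rates. We first
show, following \cite{Kun}, that $\sum_j(c_j^*-c_j)$ does not change at
all. Take a cylinder event $A$ that does not involve $y$, and
\[
 f(\si)=\mathbf 1_A(\si)\,
 \frac{\mathbf 1\{\si_y=s\}-\mathbf 1\{\si_y=s'\}}{\gamma^\si_{\{y\}}(\si_y)} .
\]
This function has summable oscillations, so $\mu(\caL f)=0$. By the DLR
equations,
\[
 0=\sum_j\mu[f(c_j^*-c_j)]
 =\mu\Bigl[\mathbf 1_A\sum_j\bigl\{(c_j^*-c_j)(\si^{y,s})
 -(c_j^*-c_j)(\si^{y,s'})\bigr\}\Bigr].
\]
The last sum converges uniformly, and $\mu$ has full support. Hence that
sum vanishes identically.

It remains to bound $\sum_j\osc_y(c_j^r-c_j^*)$. For $|x-y|\le R$ use
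$\|c_j^r-c_j^*\|_\infty\le Ce^{-mr}$. For $|x-y|>R$ use $\osc_yc_j^r=0$ and
$\osc_yc_j^*\le Ce^{-m|x-y|}$.
\end{proof}

\section{Conditional forgetting}\label{forget}

\subsection{Clocks and blocks}

We construct the process with rates $\lambda$ from independent Poisson
clocks of rate $K|\caM|$, one at each site. A ring at $x$ carries a uniform
move $g$ and a uniform number in $[0,K]$. The jump $(x,g)$ is made if that
number is below $\lambda_{x,g}(\si)$. Put
\[
 T=R^d,\qquad L=R^{2d+2},
\]
and consider only the rings in $[0,T]$. Tile the lattice by \emph{blocks},
which are cubes of side $L$. For a set $A$ of blocks, $[A]_k$ is the set of
blocks within $k$ steps of $A$ on the block lattice.

A \emph{chain} is a sequence of rings, increasing in time, in which
consecutive sites are at distance at most $2R$. Information travels only
along chains. A block $b$ is \emph{good} if every chain through a ring in
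$b$ stays within distance $L/4$ of that ring, and \emph{bad} otherwise.
This depends only on the rings in $[b]_1$. If $b$ is bad, some chain of
$n=\lceil L/(8R)\rceil$ rings starts or ends in $b$. Therefore
\begin{equation}\label{p}
 p:=\mathbb P(b\text{ is bad})\le
 2L^d\,\frac{\bigl(K|\caM|T(4R+1)^d\bigr)^n}{n!}\longrightarrow0
 \qquad(r\to\infty),
\end{equation}
because $n\ge R^{2d+1}/8$ while $TR^d=R^{2d}$.

The \emph{local process at $b$} uses only the rings in $[b]_3$. We call the
rings in $[b]_1$ \emph{inner} and those in $[b]_3\setminus[b]_1$
\emph{outer}. Let $\nu_t^\si$ be the law of the local process at time $t$,
started from $\si$ and conditioned on the outer rings with their marks.
Define
\[
 \delta=\sup\bigl\{\E\|\nu_T^\si-\nu_T^{\si'}\|_{\rm TV}:\
 \si=\si'\text{ outside }b\bigr\}.
\]

\subsection{Entropy balance}

\begin{proposition}\label{forgets}
For both $\lambda=c$ and $\lambda=c^r$, we have $\delta\to0$ as
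$r\to\infty$.
\end{proposition}

\begin{remark}
Local entropy balances go back to Holley and Stroock \cite{HS}, and they
give exponential ergodicity when a Bernoulli measure is stationary
\cite{MT}. Those balances concern the marginal in a box. We need the law
in a box \emph{given everything outside it}, since $\delta$ compares whole
configurations.
\end{remark}

\begin{proof}
Fix the outer rings. Let $\pi$ be a Gibbs law of $\Phi^r$ on the sites
within distance $R$ of $[b]_3$. The law $\nu_t=f\pi$ evolves under the
generator of the inner jumps, interrupted by finitely many deterministic
maps.

Let $Q_k$ be the set of sites within distance $4Rk$ of $b$, and put
$k_0=\lfloor L/(12R)\rfloor$ and $k_1=\lfloor L/(8R)\rfloor$. Let $\Pi_k$
be the kernel that resamples $Q_k$ from $\pi$. Define
\[
 h_k=H(\nu|\nu\Pi_k)=\pi\Bigl[f\log\frac f{\Pi_kf}\Bigr],\qquad
 E_k=\sum_{y\in Q_k}\caD_y(f).
\]
By \eqref{LS} and finite energy, $h_k\le\alpha E_k\le CL^d$. For $k\le k_1$
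the deterministic maps commute with $\Pi_k$, so they do not increase
$h_k$. We claim that between these maps, for $1\le k\le k_1$,
\begin{equation}\label{balance}
 \dot h_k\le-\kappa_1E_k+C(E_{k+1}-E_k)+CR^{2d}(h_k-h_{k-1})+C\eta L^d ,
\end{equation}
with $\kappa_1>0$ independent of $r$. We may assume $f>0$, since the
integrated inequality used below extends to all $f$ by continuity.

\emph{Step 1: the bulk.} Write $\Pi=\Pi_k$, $\bar f=\Pi f$ and
$u=f/\bar f$. With sums running over the inner jumps,
\[
 \dot h_k=\sum_j\pi\bigl[\lambda_jf\log(u^j/u)\bigr].
\]
By \eqref{dual},
\[
 \sum_j\pi\bigl[\lambda_j\{(f^j-f)-(\bar f^j-\bar f)\}\bigr]
 =\pi\Bigl[(f-\bar f)\sum_j(\lambda_j^\dagger-\lambda_j)\Bigr].
\]
Every jump whose rates depend on $Q_k$ is inner. Since $\Pi(f-\bar f)=0$,
Lemma \ref{resid} bounds the right-hand side by $\eta|Q_k|$ in absolute
value. We subtract the left-hand side from $\dot h_k$ and use the identity
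\[
 f\log\frac{u^j}u-(f^j-f)+(\bar f^j-\bar f)
 =\bar f\Bigl[u\log\frac{u^j}u-u^j+u\Bigr]+(\bar f^j-\bar f)(1-u^j).
\]
The square bracket is at most $-(\sqrt{u^j}-\sqrt u)^2$. For on-site jumps
in $Q_k$ we have $\bar f^j=\bar f$. By transitivity and finite energy,
those jumps alone contribute at most $-\kappa_1E_k$. Applying \eqref{dual}
to the last term, we obtain
\begin{equation}\label{bulk}
 \dot h_k\le-\kappa_1E_k+\sum_jM_j+\eta|Q_k|,\qquad
 M_j=\pi\bigl[\lambda_j^\dagger(\bar f^j-\bar f)(u-1)\bigr].
\end{equation}
Let $X=x+B_{r_0}$. If $X\subset Q_k$, then $M_j=0$ because
$\bar f^j=\bar f$. If $\dist(x,Q_k)>R$, then $M_j=0$ because
$\Pi(u-1)=0$. Only a boundary layer remains.

\emph{Step 2: the boundary.} For an observable $\varphi$ put
$\sfd(\varphi)=\Pi(\varphi(u-1))$. This is the difference between its
averages under $\nu$ and under $\pi$, given the spins outside $Q_k$.

For a pattern $\xi$ on $X\cap Q_k$, let
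$\varphi_{j,\xi}=\lambda_j^\dagger\mathbf 1\{\si_{X\cap Q_k}=\xi\}$. Let
$\bar f^{j,\xi}$ be the value of $\bar f^j$ when that pattern is present;
it depends only on the outside spins. Then
$M_j=\sum_\xi\pi[(\bar f^{j,\xi}-\bar f)\,\sfd(\varphi_{j,\xi})]$. Since
$|\sfd(\varphi_{j,\xi})|\le K$,
\[
 |\bar f^{j,\xi}-\bar f|\,|\sfd(\varphi_{j,\xi})|\le
 (K+1)\Bigl(\sqrt{\bar f^{j,\xi}}-\sqrt{\bar f}\Bigr)^2
 +\bar f\,\sfd(\varphi_{j,\xi})^2 .
\]
Changing the spins of $X\setminus Q_k$ one at a time gives
\begin{equation}\label{Mj}
 |M_j|\le C\sum_{y\in X\setminus Q_k}\caD_y(\bar f)
 +\sum_\xi\pi\bigl[\bar f\,\sfd(\varphi_{j,\xi})^2\bigr].
\end{equation}

To return from $\bar f$ to $f$ we use a sweeping-out relation in the
spirit of \cite{SZ}. For $y\notin Q_k$, let $\psi_{y,s}$ be the density of
the Gibbs law in $Q_k$ with boundary condition $\si^{y,s}$ relative to the
one with boundary condition $\si$. Then $\psi_{y,s}\le C$ and
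$\Pi\psi_{y,s}=1$. Writing $f^{y,s}(\si)=f(\si^{y,s})$, we also have
\[
 \bar f(\si^{y,s})=\Pi(f^{y,s}\psi_{y,s})(\si),\qquad
 \Pi(f\psi_{y,s})=\bar f\,\bigl(1+\sfd(\psi_{y,s})\bigr).
\]
Minkowski's inequality and $|\sqrt{1+v}-1|\le|v|$ yield
\begin{equation}\label{sweep}
 \caD_y(\bar f)\le C\caD_y(f)+2\sum_s\pi\bigl[\bar f\,\sfd(\psi_{y,s})^2\bigr].
\end{equation}
The sites $y$ in \eqref{Mj} lie in $Q_{k+1}\setminus Q_k$, and each occurs
for at most $C$ jumps.

Now fix the outside spins, and list the observables $\varphi_{j,\xi}$ and
$\psi_{y,s}$ that occur as $\varphi_i$. They are bounded by $C$. Each
depends on at most $CR^d$ spins of $Q_k$, all in the layer
$Q_k\setminus Q_{k-1}$, and each spin enters at most $CR^d$ of them. Thus
$F=\sum t_i\varphi_i$ satisfies
$\sum_y(\osc_yF)^2\le CR^{2d}\sum t_i^2$.

Let $h$ be the relative entropy of the conditional law of the layer under
$\nu$ with respect to that under $\pi$. The entropy inequality and
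\eqref{LS} give
\[
 \sum_it_i\,\sfd(\varphi_i)\le h+CR^{2d}\sum_it_i^2 .
\]
Optimizing in $t$, we get $\sum_i\sfd(\varphi_i)^2\le CR^{2d}h$. By the
chain rule, $\pi[\bar fh]=h_k-h_{k-1}$. Together with
\eqref{bulk}--\eqref{sweep}, this proves \eqref{balance}.

\emph{Step 3: summation.} Put $z=\exp(-R^{-2d-1/2})$ and
$\mathcal H=\sum_{k=1}^{k_1}z^kh_k$. Summation by parts gives
\begin{align*}
 \sum_{k=1}^{k_1}z^k(E_{k+1}-E_k)&\le(z^{-1}-1)\sum_{k=1}^{k_1}z^kE_k+CL^dz^{k_1},\\
 \sum_{k=1}^{k_1}z^k(h_k-h_{k-1})&\le(1-z)\mathcal H+CL^dz^{k_1}.
\end{align*}
Since $R^{2d}(1-z)\to0$ and $h_k\le\alpha E_k$, for large $r$ we have
\[
 \dot{\mathcal H}\le-\frac{\kappa_1}{2\alpha}\mathcal H+L^C(z^{k_1}+\eta).
\]
The deterministic maps do not increase $\mathcal H$, and
$\mathcal H(0)\le L^C$. Consequently
\[
 h_{k_0}(T)\le L^Cz^{-k_0}\bigl(e^{-\kappa_1T/(2\alpha)}+z^{k_1}+\eta\bigr).
\]
Here $z^{-k_0}\le e^{\sqrt R/12}$, $z^{k_1-k_0}\le Ce^{-\sqrt R/24}$ and
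$T\ge R$, while $\eta$ is exponentially small in $R$. So $h_{k_0}(T)\to0$,
uniformly in the initial configuration and the outer rings.

By Pinsker's inequality, $\nu_T^\si$ and $\nu_T^{\si'}$ are therefore close
to $\nu_T^\si\Pi_{k_0}$ and $\nu_T^{\si'}\Pi_{k_0}$. The latter two laws are
determined by their marginals outside $Q_{k_0}$. Run both processes with
the same rings. If all blocks of $[b]_1$ are good, the processes agree
outside $Q_{k_0}$. Hence $\delta\le o(1)+3^dp$, which tends to zero by
\eqref{p}.
\end{proof}

\section{One step of the expansion}\label{expand}

\subsection{Potentials on the block lattice}

We work on a torus whose side $N\ge20L$ is a multiple of $L$. Its set of
blocks is $\B$. Fix $o\in\Sigma$, and let $\si_A$ be the configuration that
equals $\si$ on the blocks of $A$ and $o$ elsewhere. Every function has
the decomposition
\[
 F=\sum_{A\subset\B}F_A,\qquad
 F_A(\si)=\sum_{A'\subset A}(-1)^{|A\setminus A'|}F(\si_{A'}).
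\]
It is the unique one in which $F_A$ depends only on $A$ and vanishes
whenever some block of $A$ is entirely in the state $o$. It follows that
$(FG)_B=\sum_{A\cup A'=B}F_AG_{A'}$. Hence the norms
\[
 |F|_{\kappa'}=\sum_Ae^{\kappa'|A|}\|F_A\|_\infty,\qquad\kappa'\ge0,
\]
are submultiplicative.

Let $\ell(A)$ be the smallest size of a connected set of blocks containing
$A$. Put $\kappa=4\cdot5^d$, $w_0=5^{-d}/4$, and
\[
 \tn W=\max_b\sum_{A\ni b}e^{\kappa|A|+\ell(A)}\|W_A\|_\infty .
\]
This seminorm ignores the constant term $W_\emptyset$.

We use the cluster expansion in the following form \cite[Theorem 5.4]{FV}.
Let nonempty sets $D\subset\B$ have weights $|\sfw(D)|\le\sfm(D)$, where
\begin{equation}\label{KP}
 \sum_{D\ni b}\sfm(D)\,e^{|D|}\le1\qquad\text{for all }b .
\end{equation}
Then the sum of $\prod\sfw(D)$ over all families of disjoint sets is the
exponential of
\begin{equation}\label{cluster}
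 \sum_{n\ge1}\sum_{D_1,\dots,D_n}\omega(D_1,\dots,D_n)\prod_k\sfw(D_k).
\end{equation}
The real coefficient $\omega$ depends only on the intersection graph and
vanishes unless that graph is connected. The sum of
$|\omega|\prod\sfm(D_k)$ over the tuples whose union contains a given block
is at most one.

\subsection{Contraction}

\begin{proposition}\label{step}
There is $\delta_0>0$, depending only on $d$, such that the following holds
for large $r$ whenever $p,\delta\le\delta_0$. For each block $b$, let $J_b$
be a complex functional of the jumps made at sites of $b$ and of the
trajectory within distance $2R$ of $b$, during $[0,T]$. Suppose that
$|e^{J_b}-1|\le\zeta_b$, where $\zeta_b$ depends only on the rings in $b$
and $\E\zeta_b^2\le\delta_0^2$. If $W_\emptyset=0$ and $\tn W\le w_0$, then
\begin{equation}\label{onestep}
 \E_\si\exp\Bigl\{\sum_bJ_b+W(\si_T)\Bigr\}=e^{W'(\si)},\qquad
 \tn{W'}\le\frac{w_0}8,\quad|W'_\emptyset|\le|\B| .
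\end{equation}
The function $W'$ is real for real data. It is holomorphic in $W$ and in
any parameters on which the $J_b$ depend holomorphically.
\end{proposition}

\begin{remark}
Polymers built from the graphical construction are familiar \cite{LS,Ott}.
There the smallness comes from updates that erase the past for all initial
conditions at once. We have no such updates, and an ordinary expansion
would lose a constant factor per block in each time step. The point is
that conditional forgetting makes each block on which a polymer weight
still depends cost a small factor, which outweighs that loss.
\end{remark}

\begin{proof}
\emph{Step 1: polymers.} Write the exponential in \eqref{onestep} as
$\prod_i(1+G_i)$. The index $i$ runs over two kinds of sources. A
\emph{static} source is a nonempty set $A_i=A$, with
$G_i=e^{W_A(\si_T)}-1$. A \emph{dynamic} source is a block, $A_i=\{b\}$,
with $G_i=e^{J_b}-1$.

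Let $\bar A$ be the union of $A$ and of all connected components of bad
blocks that meet $[A]_1$, and put $D(A)=[\bar A]_2$. A chain that visits a
good block has diameter at most $L/2$. Any other chain runs within one bad
component. So the chains that determine $G_i$, and the spins they read, lie
in $[\bar A_i]_1$. The set $\bar A_i$ is itself found by inspecting the
goodness of the blocks in $[\bar A_i]_1$. Therefore, for each given $D$,
the variable $G_i\mathbf 1\{D(A_i)=D\}$ depends only on the rings and the
initial spins in $D$.

Call a nonempty set $I$ of sources \emph{linked} if the sets $D(A_i)$,
$i\in I$, have a connected intersection graph. Put
$A_I=\bigcup_{i\in I}A_i$. Expand the product, and split each set of
sources into its linked components. By independence, the left-hand side of
\eqref{onestep} is the sum over families of disjoint sets $D$ of
$\prod\sfw(D)$, where
\[
 \sfw(D)(\si)=\sum_I\E_\si\Bigl[\prod_{i\in I}G_i\;
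 \mathbf 1\{I\text{ is linked},\ D(A_I)=D\}\Bigr].
\]

We split this further according to the union $Y$ of the bad components
that meet $[A_I]_1$. The pair $(I,Y)$ determines whether $I$ is linked, and
it determines $D=[A_I\cup Y]_2$. Let $\sfw_{I,Y}$ be the corresponding
term. It depends only on the spins in $D$. If it is nonzero, then the sets
\begin{equation}\label{pieces}
 [A_i]_2\quad(i\in I),\qquad[y]_2\quad(y\in Y)
\end{equation}
have a connected intersection graph, and their union is $D$.

Let $n$ be the number of dynamic sources in $I$. Let $P$ be the product of
$2\|W_A\|_\infty$ over its static sources. The set $Y$ contains at least
$5^{-d}|Y|$ blocks at mutual distance at least three, and their badness is
independent. The Cauchy--Schwarz inequality gives, for every $B\subset\B$,
\begin{equation}\label{first}
 \|(\sfw_{I,Y})_B\|_\infty\le2^{|B|}P\,\delta_0^{\,n+|Y|/(2\cdot5^d)} .
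\end{equation}

\emph{Step 2: forgetting in many blocks.} Put
$\delta_1=(1+2\cdot5^d+7^d)\delta_0$, and assume $\delta_1\le1$. We claim
that also
\begin{equation}\label{second}
 \|(\sfw_{I,Y})_B\|_\infty\le2^{|B|}P\,\delta_1^{\,|B|/17^d}.
\end{equation}
Choose a maximal subset $B'\subset B$ whose blocks are at distance at least
$9$ from each other and at least $5$ from the dynamic sources. Then
$|B|\le17^d(|B'|+n)$. In the alternating sum that defines
$(\sfw_{I,Y})_B$, fix the choice of initial state in each block of
$B\setminus B'$. There are $2^{|B\setminus B'|}$ such choices.

For $b\in B'$, let $\Gamma_b$ be the event that all blocks at distance
exactly $3$ from $b$ are good. It depends on the rings in
$[b]_4\setminus[b]_1$. Let $V_b$ be the set of sites within distance $2.5L$
of $b$. On $\Gamma_b$, no chain joins the $3R$-neighborhood of $V_b$ to the
sites farther than $2.9L$ from $b$. Likewise, no chain joins the
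$3R$-neighborhood of the complement of $V_b$ to the sites within $2.1L$ of
$b$. Indeed, such a chain would have a ring in one of those good blocks and
would move more than $L/4$ away from it.

Two things follow on $\Gamma_b$. The final spins in $V_b$ are those of the
local process at $b$. The trajectory outside $V_b$ depends neither on the
rings in $[b]_1$ nor on the initial state of $b$.

Let $O_b$ consist of the final spins in $V_b$ of the local process at $b$,
together with the goodness of the blocks in $[b]_2$. Its conditional law
given the outer rings depends on which of the two initial states $b$ has.
Let $\vartheta_b$ be the total variation distance between these two laws.
The goodness pattern is constant except with probability at most $5^dp$,
so
\[
 \E\vartheta_b\le\delta+2\cdot5^dp .
\]

Now condition on all rings outside $\bigcup_{b\in B'}[b]_1$. This determines
$B''=\{b\in B':\Gamma_b\text{ holds}\}$. Condition also on the rings in
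$[b]_1$ for $b\in B'\setminus B''$, and fix the initial states of those
blocks. The integrand of $\sfw_{I,Y}$ is then a fixed function of the
variables $O_b$, $b\in B''$. It is bounded by $P\prod\zeta$, where the
product is over the dynamic sources. These variables are conditionally
independent, and the law of $O_b$ does not depend on the initial state of
any other block of $B'$.

The alternating sum over $B''$ therefore integrates that function against
a product of signed measures with masses $2\vartheta_b$. Summing over the
states in $B'\setminus B''$ as well, we get the bound
\[
 2^{|B'|}P\prod\zeta\ \prod_{b\in B'}\bigl(\vartheta_b+\mathbf 1_{\Gamma_b^c}\bigr).
\]
Its factors depend on disjoint sets of rings. Its mean is thus at most
$2^{|B'|}P\delta_1^{\,n+|B'|}$, which proves \eqref{second}.

\emph{Step 3: summation.} The geometric mean of \eqref{first} and
\eqref{second} gives
\[
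 \|(\sfw_{I,Y})_B\|_\infty\le P\,\delta_2^{\,|B|+n+|Y|},\qquad
 \delta_2=2\delta_1^{1/(4\cdot17^d)} .
\]
Put $\kappa'=\kappa+\log(8/w_0)$, and choose $\delta_0$ so small that
$\delta_2e^{\kappa'}\le1$. Only sets $B\subset D$ contribute, so
\begin{equation}\label{alg}
 |\sfw_{I,Y}|_{\kappa'}\le P\,\delta_2^{\,n+|Y|}\,e^{|D|}.
\end{equation}

We verify \eqref{KP} for $\sfm(D)=|\sfw(D)|_{\kappa'}e^{\ell(D)}$. Give
each set $E$ in \eqref{pieces} the weight
\[
 t(E)=e^{2|E|+\ell(E)}\times\begin{cases}
 2\|W_A\|_\infty&\text{for a static source }A,\\
 \delta_2&\text{for a dynamic source or a bad block.}\end{cases}
\]
Both $|\cdot|$ and $\ell$ are subadditive on families with connected
intersection graph. By \eqref{alg}, the left-hand side of \eqref{KP} is
therefore at most the sum of $\prod t(E)$ over the connected families that
cover $b$. Since $|[A]_2|\le5^d|A|$ and $\ell([A]_2)\le\ell(A)+5^d|A|$,
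\[
 \sum_{E\ni b}t(E)\,e^{|E|}\le5^d\bigl(2w_0+2\delta_2e^\kappa\bigr)\le1 .
\]
By induction on their depth, the trees of intersecting sets with root $E$
have total weight at most $t(E)e^{|E|}$. Every connected family that covers
$b$ has a spanning tree whose root contains $b$. This gives \eqref{KP}.

Let $W'$ be the series \eqref{cluster}. It converges in $|\cdot|_{\kappa'}$
by submultiplicativity. A tuple contributes to $W'_B$ only if
$B\subset\bigcup D_k$, and then $\ell(B)\le\sum\ell(D_k)$. For nonempty $B$
we have $e^{\kappa|B|}\le(w_0/8)e^{\kappa'|B|}$. The bound on the tuples
that cover a given block now yields $\tn{W'}\le w_0/8$ and
$|W'_\emptyset|\le|\B|$. Reality and holomorphy are inherited from the
polymer weights.
\end{proof}

\section{Proof of the theorem}\label{proof}

By \eqref{p} and Proposition \ref{forgets}, we can fix $r$ so large that
$p,\delta\le\delta_0$ for both $c$ and $c^r$, and also
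$e^{\eta TL^d}-1\le\delta_0/2$. This fixes $L$ and $T$, on which constants
may now depend.

All the functionals used below satisfy
\[
 |J_b|\le a_0n_b+TL^d(\eta+Ca_0)\qquad\text{for }\|a\|\le a_0,
\]
where $n_b$ is the number of rings in $b$. This number is Poisson, so we
can fix $a_0>0$ such that Proposition \ref{step} applies to all of them,
for complex $a$ and for all $N$.

\subsection{Forward evolution}

Let $P_t^a$ be the semigroup with rates $ce^a$ on the torus. Take
$\lambda=c$ and
\[
 J_b=\sum_{\text{jumps in }b}a_j(\si_{s-})
 -\int_0^T\sum_{j\text{ in }b}c_j(e^{a_j}-1)(\si_s)\,\id s .
\]
The left-hand side of \eqref{onestep} is then $P_T^ae^W$. Since
$P^a_T1=1$, the derivative of $W'$ at $W=0$ is $P_T^a$. Cauchy's estimate
gives
\begin{equation}\label{lin}
 \tn{P_T^aF}\le\tfrac18\tn F,\qquad
 |(P_T^aF)_\emptyset-F_\emptyset|\le w_0^{-1}|\B|\,\tn F .
\end{equation}

For real $a$ and local $f$, it follows that
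$\osc_y(P_{nT}^af)\le C_f8^{-n}$ for all $y$ and $N$. The same bound holds
on $\Z^d$, by letting $N\to\infty$. Finite speed of propagation \cite{Lig}
gives also $\osc_y(P^a_{nT}f)\le C_fe^{Cn-|y|}$. Summing the smaller of the
two bounds over $y$, we see that $\sup P_t^af-\inf P_t^af$ decays
exponentially along $t=nT$. As this quantity is nonincreasing, it decays
exponentially for all $t$.

This proves that $\mu_a$ is unique and is approached exponentially fast. In
particular $\mu_0=\mu$. The stationary laws $\rho_N^a$ on the tori converge
to $\mu_a$, because their limit points are stationary.

For complex $a$, apply \eqref{lin} to the sum $F$ of the block translates
of $f$. The holomorphic functions $|\B|^{-1}(P_{nT}^aF)_\emptyset$ converge
uniformly as $n\to\infty$, and they are bounded uniformly in $N$. For real
$a$ the limit is $\rho_N^a(f)$. By Vitali's theorem, $\mu_a(f)$ extends
holomorphically to the ball.

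\subsection{Evolution of the density}

Let $\pi$ be the Gibbs law of $\Phi^r$ on the torus. By \eqref{dual}, a
density $u$ with respect to $\pi$ evolves under the rates $ce^a$ according
to
\[
 \partial_tu=\sum_jc_j^r\bigl(e^{a_j^j}u^j-u\bigr)
 +\Bigl[V-\sum_jc_j(e^{a_j}-1)\Bigr]u .
\]
Pass from the constant configuration $o$ to $\si$ one site at a time, in a
fixed order. By Lemma \ref{resid}, this writes $V=V(o)+\sum_yv_y$, where
$|v_y|\le\eta$ and $v_y$ depends on the spins within distance $2R$ of $y$.

By the Feynman--Kac formula, the evolution of $u=e^W$ over a time $T$ is
then given, up to a constant factor, by \eqref{onestep} with $\lambda=c^r$
and
\[
 J_b=\sum_{\text{jumps in }b}a_j(\si_s)+\int_0^T\Bigl[\sum_{y\in b}v_y
 -\sum_{j\text{ in }b}c_j(e^{a_j}-1)\Bigr](\si_s)\,\id s .
\]
Put $\caR_a(W)=W'-W'_\emptyset$. This holomorphic map sends the ball
$\tn W\le w_0$ into the ball of radius $w_0/8$. By Cauchy's estimate it is
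a contraction with constant $1/4$ on the ball of radius $w_0/2$. Its fixed
point $W^N(a)$ is holomorphic in $a$, and $\tn{W^N(a)}\le w_0/8$.

For real $a$, the positive measure $e^{W^N(a)}\pi$ is an eigenmeasure of an
irreducible Markov kernel. Hence
\begin{equation}\label{torus}
 \rho_N^a\propto e^{W^N(a)}\,\pi .
\end{equation}
In particular $W^N(a)$ is invariant under block translations, first for
real $a$ and then, by analyticity, for all $a$.

Now start from $\rho_N=\rho_N^0$ and switch on $a$ for a time $t=nT+s$,
where $0\le s<T$. Since $\rho_N$ is stationary for $a=0$, we may first let
it evolve for a time $T-s$ without perturbation. The first step is then a
full step, with $a$ present in $J_b$ during only part of the interval, and
Proposition \ref{step} applies to it. Therefore
\begin{equation}\label{Zexp}
 Z^a_{N,t}=\text{const}\cdot e^{W^N_t(a)-W^N(0)},\qquad
 \tn{W_t^N(a)-W^N(a)}\le w_0\,4^{-n}.
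\end{equation}
The constant is nonzero and independent of $\si$. The function $W^N_t(a)$
is holomorphic in $a$ and equals $W^N(0)$ at $a=0$. In particular
$Z^a_{N,t}$ has no zeros.

\subsection{Thermodynamic limit}

Every finite set $A$ of blocks of $\Z^d$ embeds in all large tori. By
Montel's theorem, any sequence of tori has a subsequence along which each
$W_A^N(a)$ converges, locally uniformly in $a$, to a holomorphic $W_A(a)$.
The limit is invariant under block translations and satisfies
$\tn{W(a)}\le w_0/8$.

The terms with $\ell(A)>k$ contribute at most $Ce^{-k}$ to the cost of any
local change, uniformly in $N$. So these costs converge uniformly in $\si$,
and the DLR equations for \eqref{torus} pass to the limit. For real $a$,
the law $\mu_a$ is thus Gibbs for $\Phi^r-W(a)$.

A measure of full support has at most one continuous version of its
conditional probabilities. Hence $\Delta_jW(a)$ does not depend on the
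subsequence, first for real $a$ and then for complex $a$. Together with
\eqref{Zexp}, this proves \eqref{exact}.

It remains to put the potential in the stated form. Assign each $W_A$ to a
connected set of $\ell(A)$ blocks containing $A$, covariantly under block
translations. Then average the resulting potential over the $L^d$ shifts
within a block. Call the result $\widehat W(a)$, and put
$\Phi_a=\Phi^r-\widehat W(a)$. The averaging does not change the costs,
since $\mu_a$ is translation invariant by uniqueness.

With $m_0=1/(2L^d)$, the bound on $\tn{W(a)}$ shows that
$\|\Phi_a\|_{3m_0/2}$ is bounded uniformly in $a$. Each term of $\Phi_a$ is
holomorphic, so $\Phi_a$ is holomorphic in the norm $\|\cdot\|_{m_0}$. This
proves (ii).

Finally, $\Phi_0$ and $\Phi$ are both potentials for $\mu$. They have the
same finite-volume Gibbs laws, so $\Phi_0$ is strongly mixing. After
decreasing $a_0$, Lemma \ref{static} shows that $\Phi_a$ is strongly mixing
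for all real $\|a\|<a_0$. Hence $ce^a\in\caG$. This proves (i), and with it
the openness of $\caG$. \qed

\section{Conclusions}

For non-conservative lattice dynamics, McLennan's correction is the first
term of a convergent series for a Gibbs potential. The construction does
not rely on detailed balance. It can be restarted at every dynamics whose
steady state is a strongly mixing short-range Gibbs measure, and the
potential then moves according to \eqref{flow}. Entropy flux and traffic
contribute equally at equilibrium, whereas elsewhere both must be kept.

Our radius of convergence is not quantitative, and we have not determined
the extent of $\caG$. Corollary \ref{cont} leaves two ways for the ensemble
to end, and it would be interesting to know which occurs in a given driven
model. Critical points and phase coexistence lie outside our hypotheses. So
do conservative dynamics, for which long-range correlations are expected
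\cite{GLMS} and a short-range potential should in general not exist.

\end{document}
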